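\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\frC}{\mathfrak C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\avg}[1]{\langle #1\rangle}

\begin{document}

\title{The exact size of the singular set of double phase minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the largest possible Hausdorff dimension of the singular set of a scalar double phase minimizer, for all exponents. Whenever bounded minimizers can be singular, this dimension is strictly larger than $d-p$, and it is attained by a minimizer without the Meyers property. Beyond an explicit threshold, a bounded minimizer can be discontinuous on a set of almost full measure. We also obtain the exact ranges for local boundedness, partial regularity and full regularity.
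\end{abstract}

\maketitle

\section{Introduction}

We determine how large the singular set of a local minimizer of
\begin{equation}\label{F}
\mathcal F(u)=\int_\Omega\Big(\frac{|\nabla u|^p}{p}+a(x)\frac{|\nabla u|^q}{q}\Big)\,dx
\end{equation}
can be. Here $\Omega\subset\R^d$ is bounded and open, $d\ge2$, $1<p<q<\infty$, and the weight $a\geq 0$ is H\"older continuous of order $\alpha$.

The first irregular minimizers go back to Zhikov \cite{Zhi} and to Esposito, Leonetti and Mingione \cite{ELM}. For $p<d<d+\alpha<q$, Fonseca, Mal\'y and Mingione \cite{FMM} obtained sets of non-Lebesgue points of dimension close to $d-p$. Balci, Diening and Surnachev \cite{BDS}, building on \cite{BDS20}, treated all exponents for which the condition
\begin{equation}\label{R}\tag{R}
q\le p+\alpha\max\Big\{1,\frac{p-1}{d-1}\Big\}
\end{equation}
fails. Their minimizer belongs to no $W^{1,P}$ with $P>p$, and for $p<d$ it has a closed set of non-Lebesgue points of dimension $d-p$. As far as we know, this has remained the record, see the survey \cite{DM}.

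The number $d-p$ bounds the dimension of the non-Lebesgue points of any $W^{1,p}$ function. It does not bound the set of discontinuities, or the singular set in the usual sense of regularity theory. We show that both can be larger, and we prove matching upper bounds.

On the positive side, let $\alpha\le1$. Minimizers have H\"older continuous gradients if $q/p\le1+\alpha/d$, or if they are bounded and $q\le p+\alpha$; see Colombo and Mingione \cite{CM1,CM2} and Baroni, Colombo and Mingione \cite{BCM}. H\"ast\"o and Ok \cite{HO} recently added the range $p>d$, $q<p+\alpha\frac{p-1}{d-1}$. Partial regularity theorems for nonautonomous integrands, such as \cite{DP}, restrict $q/p$. For general $(p,q)$-growth, Hirsch and Sch\"affner \cite{HS} proved local boundedness when $\frac1p-\frac1q\le\frac1{d-1}$, which is optimal by the examples of Giaquinta and Marcellini \cite{Mar}.

\subsection{Model}
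Let $\alpha>0$ and $\bar\alpha=\max\{1,\alpha\}$. We write $a\in\mathcal A^\alpha$ if $a\ge0$ and, for some $H>0$,
\begin{equation}\label{H}
|a(x)^{1/\bar\alpha}-a(y)^{1/\bar\alpha}|^{\bar\alpha}\le H|x-y|^\alpha\qquad(x,y\in\Omega).
\end{equation}
For $\alpha\le1$ this just means $0\le a\in C^{0,\alpha}$. For $\alpha>1$ it is a form of the decay condition of \cite{BCDM}. By $C^\alpha$ we mean $C^{k,\alpha-k}$ with $k=\lceil\alpha\rceil-1$.

We consider three sets $\NL(u)\subset\Disc(u)\subset\Sing(u)$:
\begin{itemize}
\item $\NL(u)$ consists of the non-Lebesgue points of $u$;
\item $\Disc(u)$ consists of the points $x$ with $\lim_{r\to0}\osc_{B_r(x)}u>0$;
\item $\Sing(u)$ consists of the points with no neighbourhood on which $\nabla u$ is H\"older continuous.
\end{itemize}
Suprema and oscillations are essential ones. Put
\[
\gamma=1-\frac{\alpha}{q-p},\qquad \sigma=d-\frac{\alpha p}{q-p},\qquad s=1+\frac{q(d-1-p)}{p+\alpha}.
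\]
Then $\sigma=d-p+p\gamma$ and $s=d-p+(q-p-\alpha)\frac{d-1-p}{p+\alpha}$. If \eqref{R} fails, then $0<\gamma<1$ and $\max\{0,d-p\}<\sigma<d$. In that case $\sigma\ge s$ is equivalent to
\begin{equation}\label{B}\tag{B}
q(d-1-p)\le p(d-1+\alpha).
\end{equation}

\subsection{Main results}

\begin{theorem}[maximal singular sets]\label{T1}
Suppose that \eqref{R} fails. Let $\Omega=(-1,1)^d$ and $\varepsilon>0$. There are a weight $a\in\mathcal A^\alpha\cap C^\alpha(\overline\Omega)$ and a bounded minimizer $u$ of \eqref{F}, with smooth boundary values, having all of the following properties.
\begin{itemize}
\item[(a)] $\dim_\cH\Sing(u)=\min\{d,\max\{\sigma,s\}\}$, and $u\notin W^{1,P}_\loc(\Omega)$ for every $P>p$.
\item[(b)] If $p<d$, then $\NL(u)$ contains a compact set $\Sigma$ of dimension $d-p$. If $p<d-1$, then moreover $\cH^h(\Sigma)>0$ for $h(r)=r^{d-p}\log^{1-p}(e+1/r)$.
\item[(c)] If $p<d-1$, then $\dim_\cH\Disc(u)=\min\{d,s\}>d-p$. If $s>d$, then $|\Omega\setminus\Disc(u)|<\varepsilon$.
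\end{itemize}
\end{theorem}

Theorem~\ref{T1} contains \cite[Theorem~1]{BDS}. The set found there is $\cH^{d-p}$-null, whereas for $p<d-1$ our $\Sigma$ is not even $\sigma$-finite for $\cH^{d-p}$. No $W^{1,p}$ function allows a power of the logarithm below $1-p$ in (b), see \cite[Theorems 5.1.13 and 6.2.1]{AH}. The next theorem shows that (a) and (c) are optimal.

\begin{theorem}[partial regularity]\label{T2}
Let $a\in\mathcal A^\alpha$ and let $u$ be a locally bounded local minimizer of \eqref{F}.
\begin{itemize}
\item[(a)] If \eqref{R} holds, then $\Sing(u)=\emptyset$.
\item[(b)] If \eqref{R} fails and $s\le d$, then $\cH^{\max\{\sigma,s\}}(\Sing(u))=0$.
\item[(c)] Suppose that \eqref{R} fails. If $p<d-1$ and $s\le d$, then $\cH^s(\Disc(u))=0$. If $p=d-1$, then $\dim_\cH\Disc(u)\le1$. If $d-1<p<d$, then $\cH^{d-p}(\Disc(u))=0$. If $p\ge d$, then $u$ is continuous.
\end{itemize}
\end{theorem}

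For $\alpha\le1$, part (a) is new only at the endpoint $q=p+\alpha\frac{p-1}{d-1}$, $p>d$.

\begin{theorem}[local boundedness]\label{T3}
If \eqref{B} holds and $a\in\mathcal A^\alpha$, then every local minimizer of \eqref{F} is locally bounded. If \eqref{B} fails and $\varepsilon>0$, then on $\Omega=(-1,1)^d$ there are $a\in\mathcal A^\alpha\cap C^\alpha(\overline\Omega)$ and a local minimizer which is unbounded near every point outside a set of measure less than $\varepsilon$.
\end{theorem}

The three theorems give the following classification.

\begin{corollary}
Let $a$ range over $\mathcal A^\alpha$ and let $\Omega=(-1,1)^d$.
\begin{itemize}
\item $\Sing(u)=\emptyset$ for all local minimizers if and only if \eqref{R} and \eqref{B} hold.
\item $|\Sing(u)|=0$ for all local minimizers if and only if \eqref{B} holds.
\item $|\Sing(u)|=0$ for all bounded local minimizers if and only if
\[q(d-1-p)\le(d-1)(p+\alpha).\]
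\end{itemize}
\end{corollary}

For example, let $d=4$, $p=2$, $\alpha=1$, so that $d-p=2$. Bounded minimizers are regular for $q\le3$. The maximal dimension of their singular set is $4-\frac2{q-2}$ for $3<q\le8$, and $1+\frac q3$ for $8\le q\le9$. For $q>9$ they can be discontinuous on a set of almost full measure.

\subsection{Outline}
Section~\ref{S2} collects the tools. Section~\ref{S3} reduces the examples to statements about Sobolev functions. Sections~\ref{S4} and~\ref{S5} contain the constructions which produce $\sigma$ and $s$, and the proof of Theorem~\ref{T1}. The regularity results are proved in Section~\ref{S6}, which is independent of Sections~\ref{S3}--\ref{S5}. Section~\ref{S7} compares the method with \cite{BDS}.

\section{Definitions and auxiliary results}\label{S2}

We write $x=(\bar x,x_d)$. The mean of $v$ over $B$ is $\avg v_B$, and $\cM$ is the centred maximal operator. If $T$ is the $\rho$-neighbourhood of a segment, and $B,B'$ are balls centred on the segment with radii in $[c\rho,\rho]$, then Poincar\'e's inequality along a chain of balls gives
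\begin{equation}\label{chain}
|\avg v_B-\avg v_{B'}|\le C(d,c)\,\rho^{1-d}\int_T|\nabla v|\,dx.
\end{equation}
We also recall from \cite[Section 2.4]{EG} that for $f\in L^1_\loc$ and $0<t<d$,
\begin{equation}\label{dens}
\lim_{r\to0}r^{-t}\int_{B_r(x)}|f|\,dy=0\quad\text{for $\cH^t$-a.e.\ }x.
\end{equation}

\subsection{Local minimizers}
A local minimizer is a function $u\in W^{1,1}_\loc(\Omega)$ of locally finite energy whose energy cannot be lowered by a compactly supported $W^{1,1}$ perturbation. Put $A(x,\xi)=(|\xi|^{p-2}+a(x)|\xi|^{q-2})\xi$. Then $\int A(x,\nabla u)\cdot\nabla\psi\,dx=0$ for every compactly supported $\psi$ of finite energy. In particular, $u$ obeys the maximum and minimum principles on balls.

Let $v=(u-k)_+$, and let $0\le\zeta\le1$ be Lipschitz with compact support. If the right-hand side below is finite, then $\zeta^qv$ is a test function, and Young's inequality gives
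\begin{equation}\label{cacc}
\int\zeta^q\big(|\nabla v|^p+a|\nabla v|^q\big)\,dx\le C(p,q)\int\big(v^p|\nabla\zeta|^p+av^q|\nabla\zeta|^q\big)\,dx.
\end{equation}
The function $(u(x_0+r\,\cdot)-k)/M$ is a local minimizer for the weight $(M/r)^{q-p}a(x_0+r\,\cdot)$. This weight satisfies \eqref{H} with the constant
\begin{equation}\label{scal}
H\,(Mr^{-\gamma})^{q-p}.
\end{equation}

We use two results from the literature. The first collects the regularity theory for Orlicz growth.

\begin{lemma}[Lieberman \cite{Lie}]\label{Lie}
Let $u$ be a local minimizer and $a\in\mathcal A^\alpha$.
\begin{itemize}
\item[(i)] $\nabla u$ is locally H\"older continuous in $\{a>0\}$. If $0<\sup_Ba\le\Lambda\inf_Ba$ on a ball $B\Subset\Omega$, then $\sup_{\frac12B}(u-k)_+^p\le C(d,p,q,\Lambda)\avg{(u-k)_+^p}_B$ for all $k\in\R$.
\item[(ii)] Let $\lambda\in[0,1]$ and $A_\lambda(\xi)=(\lambda|\xi|^{p-2}+(1-\lambda)|\xi|^{q-2})\xi$. If $z\colon B_1\to[0,1]$ is a weak solution of $\operatorname{div}A_\lambda(\nabla z)=0$ with locally finite energy, then $|\nabla z|\le\Lambda_0(d,p,q)$ in $B_{1/2}$.
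\end{itemize}
\end{lemma}

\begin{lemma}[{\cite[Theorem 1.3]{BCM}}]\label{BCM}
Let $0\le a\in C^{0,\alpha'}$ with $0<\alpha'\le1$. If a local minimizer $u$ is in $C^{0,\gamma'}$, where $0<\gamma'<1$ and $q<p+\alpha'/(1-\gamma')$, then $\nabla u$ is locally H\"older continuous.
\end{lemma}

\subsection{Generalized Cantor sets}
We use the sets of \cite{BDS} with different parameters. Let $0<t\le n$ and $\beta\in\R$, with $\beta\ge0$ if $t=n$. Put
\[
L(r)=\log(e+1/r),\qquad h_{t,\beta}(r)=r^tL(r)^\beta,\qquad l_k=2^{-nk/t}(1+k/k_0)^{-\beta/t}.
\]
We fix $k_0\geq1$ so large that $l_{k+1}\le(\frac12-2\kappa)l_k$ for all $k$, where $\kappa>0$ if $t<n$ and $\kappa=0$ if $t=n$.

Start from $[0,1]$, and replace each interval of length $l_k$ by its two outer closed subintervals of length $l_{k+1}$. Let $\frC=\frC^n_{t,\beta}\subset\R^n$ be the $n$-th Cartesian power of the limit set. Its $k$-th generation $\cQ_k$ consists of $2^{nk}$ non-overlapping cubes of side $l_k$. The Cantor measure $\mu$ gives mass $2^{-nk}$ to each of them. For $\mu$-a.e.\ $x$ there is a unique cube $Q_k(x)\in\cQ_k$ containing $x$. Note that $\frC^n_{n,0}=[0,1]^n$, and that in this case $\mu$ is Lebesgue measure.

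Write $h=h_{t,\beta}$. Since $h(l_k)\approx2^{-nk}$ and $l_{k+1}\approx l_k$, for $r\le10$ we have
\begin{equation}\label{cantor}
\mu(B_r(x))\lesssim h(r),\qquad |\{\dist(\cdot,\frC)\le r\}|\lesssim r^n/h(r).
\end{equation}
Thus $\frC$ has box dimension $t$. Every Borel subset of positive $\mu$-measure contains a compact set of positive $\cH^h$-measure, and hence of dimension $t$.

\section{General examples framework}\label{S3}

As in \cite{Zhi,BDS}, we compare the minimizer with a function which is locally constant where the weight is positive. For a nonempty open set $G\subsetneq\R^d$ put
\[
\cE(v)=\int_G\dist(x,\R^d\setminus G)^\alpha|\nabla v|^q\,dx.
\]
Let $\delta_G$ be a regularized distance to $\R^d\setminus G$. It is comparable to the distance, smooth in $G$, and satisfies $|D^j\delta_G|\lesssim\delta_G^{1-j}$, see \cite[Chapter VI]{Ste}. Then $a=\delta_G^\alpha$ belongs to $\mathcal A^\alpha\cap C^\alpha(\overline\Omega)$. Throughout Sections~\ref{S3}--\ref{S5}, $\Omega=(-1,1)^d$.

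\begin{lemma}\label{frame}
Let $w\in W^{1,p}_\loc(\R^d)$ be locally constant on $G$, and let $a=\delta_G^\alpha$. For $\eta>0$ let $u_\eta$ minimize $\mathcal F$ in $\eta w+W^{1,p}_0(\Omega)$. Extend $v_\eta=u_\eta/\eta$ by $w$ outside $\Omega$. Then
\[
\|v_\eta\|_{W^{1,p}(\Omega)}\lesssim\|w\|_{W^{1,p}(\Omega)},\qquad
\cE(v_\eta)\lesssim\eta^{p-q}\|\nabla w\|_{L^p(\Omega)}^p.
\]
If $w$ is bounded, then so is $u_\eta$.
\end{lemma}

\begin{proof}
Since $a|\nabla w|^q=0$, we have $\mathcal F(\eta w)=\eta^p\|\nabla w\|_{L^p(\Omega)}^p/p$. The direct method gives a unique minimizer. The estimates follow from $\mathcal F(u_\eta)\le\mathcal F(\eta w)$ and Poincar\'e's inequality. Boundedness follows by truncation.
\end{proof}

\begin{definition}
A \emph{block} $(w,G,U)$ consists of an open axis-parallel cube $U$, an open subset $G$ of the horizontal slab spanned by $U$, and a function $w\in W^{1,p}_\loc(\R^d)$ with values in $[0,1]$. We require that $w$ be locally constant on $G$, smooth outside a compact subset of $U$, zero below the slab and constant above it.

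A sequence $v_j\in W^{1,p}_\loc(\R^d)$ is \emph{adapted} to the block if $\cE(v_j)\to0$ and $v_j=w$ on $G$ outside a fixed bounded set.
\end{definition}

By Poincar\'e's inequality, an adapted sequence satisfies
\begin{equation}\label{term}
v_j\to w\quad\text{in }L^1_\loc(G')\text{ for every unbounded component }G'\text{ of }G.
\end{equation}
Translates and dilates of blocks are blocks. We fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\section{Irregularity of minimizers: products of Cantor sets}\label{S4}

Assume that \eqref{R} fails. Then $0<\gamma<1$, and $\tau:=d-p+\gamma(p-1)$ lies in $(0,d-1)$. We choose $X\subset\R^{d-1}$, $Y\subset\R$ and a gauge $g$ in one of two ways.
\begin{itemize}
\item[(I)] $X=\frC^{d-1}_{\tau,2+\beta(p-1)}$, $Y=\frC^1_{\gamma,\beta}$ and $g=h_{\gamma,\beta}$, where $\beta=\frac{q+2}{q-p}$.
\item[(II)] For $p<d$: $X=\frC^{d-1}_{d-p,2}$, $Y=\{0\}$ and $g=1$.
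\end{itemize}
Let $\mu$ and $\lambda$ be the natural probability measures on $X$ and $Y$. In both cases \eqref{cantor} holds for $Y$ with the gauge $g$, and for $X$ with the gauge
\[f(r)=r^{d-p}g(r)^{p-1}L(r)^2.\]

\subsection{Competitor and auxiliary function}
Put $\delta_1(\bar x)=\min\{1,\dist(\bar x,X)\}$ and $\delta_2(x_d)=\dist(x_d,Y)$. Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Define
\[
w(x)=\int\Theta\Big(\frac{x_d-y}{\delta_1(\bar x)}\Big)\,d\lambda(y),\quad
G=\{-4<x_d<5,\ \delta_1<\delta_2\},\quad U=(-4,5)^d.
\]

\begin{lemma}
The triple $(w,G,U)$ is a block.
\end{lemma}

\begin{proof}
On $G$ we have $w=\lambda((-\infty,x_d))$, which is locally constant. Also $w=0$ for $x_d\le-1$, $w=1$ for $x_d\ge2$, and $w$ is smooth outside $[-1,2]^d$. Where $\delta_1>0$ we have $|\nabla w|\lesssim\delta_1^{-1}\lambda([x_d-\delta_1,x_d+\delta_1])$. Hence $|\nabla w|\lesssim g(\delta_1)/\delta_1$ and $\int_\R|\nabla w|\,dx_d\lesssim1$. Summing over dyadic $r\le1$, we get
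\[
\int_U|\nabla w|^p\,dx\lesssim\sum_r\frac{r^{d-1}}{f(r)}\Big(\frac{g(r)}r\Big)^{p-1}=\sum_rL(r)^{-2}<\infty.
\]
The same bound holds, uniformly in $r_0\in(0,1)$, for the Lipschitz functions obtained by replacing $\delta_1$ with $\max\{\delta_1,r_0\}$. They converge to $w$ a.e., so $w\in W^{1,p}_\loc$.
\end{proof}

For $v\in W^{1,p}_\loc(\R^d)$, $\bar x\in X$ and $t\in J:=[-2,3]\setminus Y$, let $V_{\bar x}(t)$ be the mean of $v$ over the ball with centre $(\bar x,t)$ and radius $\delta_2(t)/8$.

\begin{lemma}\label{gaps}
If $v=v_j$ belongs to an adapted sequence and $j$ is large, then
\begin{equation}\label{half}
\int_X\Big(V_{\bar x}(3)-V_{\bar x}(-2)-\int_J|V_{\bar x}'|\,dt\Big)\,d\mu(\bar x)\ge\frac12.
\end{equation}
\end{lemma}

\begin{proof}
The slabs $\{-4<x_d<-1\}$ and $\{2<x_d<5\}$ lie in $G$. So by \eqref{term}, $V_{\bar x}(3)-V_{\bar x}(-2)\to1$ uniformly in $\bar x$.

The function $V_{\bar x}$ is locally Lipschitz on $J$, and $|V'_{\bar x}(t)|$ is at most twice the mean of $|\nabla v|$ over the same ball. A point $y$ of this ball satisfies $\delta_2(y_d)\approx\delta_2(t)$ and $|y-(\bar x,t)|<\delta_2(y_d)/7$. By Fubini's theorem,
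\[
\int_X\int_J|V'_{\bar x}|\,dt\,d\mu\lesssim\int|\nabla v|\,b\,dy,\qquad
b(y)=\mathbf 1_{(-3,4)}(y_d)\,\delta_2^{1-d}\,\mu\big(B_{\delta_2/7}(\bar y)\big).
\]
Where $b>0$ we have $\delta_1\le\delta_2/7$, so $\dist(y,\R^d\setminus G)\gtrsim\delta_2$. Moreover $b\lesssim\delta_2^{1-d}f(\delta_2)$ and $\int b\,d\bar y\lesssim1$. Summing over dyadic $r\le4$, we find
\[
\int\delta_2^{-\frac\alpha{q-1}}b^{q'}dy\lesssim\sum_r\frac r{g(r)}\big(r^{1-d-\alpha}f(r)\big)^{\frac1{q-1}}
=\sum_r\Big(\Big(\frac{r^\gamma}{g(r)}\Big)^{q-p}L(r)^2\Big)^{\frac1{q-1}}.
\]
In case (I) the terms equal $L(r)^{-q'}$, and in case (II) they decay geometrically. By H\"older's inequality, $\int|\nabla v|b\,dy\lesssim\cE(v)^{1/q}\to0$.
\end{proof}

\subsection{Size of the singular set}
Case (II) is the subdimensional example of \cite{BDS}.

\begin{proposition}\label{PII}
In case (II), inequality \eqref{half} implies that $\NL(v)\cap U$ contains a compact set of dimension $d-p$.
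\end{proposition}

\begin{proof}
The limits $V_{\bar x}(0\pm)$ exist for $\mu$-a.e.\ $\bar x$, and they differ on a set of positive measure. If they differ, then $(\bar x,0)$ is not a Lebesgue point.
\end{proof}

\begin{proposition}\label{PI}
In case (I), inequality \eqref{half} implies $\dim_\cH(\Sing(v)\cap U)\ge\sigma$, and $\nabla v\notin L^P(U)$ for all $P>p$.
\end{proposition}

\begin{proof}
Let $S\subset\Sing(v)$ be the compact set of points of $X\times Y$ near which $\nabla v$ is essentially unbounded. We claim that
\begin{equation}\label{claim}
\nabla v\in L^P(U),\ P\ge p\quad\Longrightarrow\quad\dim_\cH S\ge\sigma_P:=d-(d-1-\tau)P'.
\end{equation}
Here $\sigma_p=\sigma$, and $\sigma_P$ is strictly increasing in $P$. Since $\dim_\cH(X\times Y)\le\tau+\gamma=\sigma$, both assertions follow from \eqref{claim}.

Let $I$ be an interval of length $l$ in the construction of $Y$, and let $I^*$ be its closed $\kappa l$-neighbourhood. The gaps next to $I$ have length at least $4\kappa l$. So disjoint intervals $I$ have disjoint $I^*$, and $\delta_2=\kappa l$ at the ends of $I^*$. Let $\Delta(\bar x,I)$ be the absolute value of the increment of $V_{\bar x}$ between these ends. If $c$ is the centre of $I$, then
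\begin{equation}\label{Delta}
\Delta(\bar x,I)\lesssim l\,\avg{|\nabla v|}_{B_l((\bar x,c))}.
\end{equation}
For every finite cover of $Y$ by disjoint construction intervals,
\begin{equation}\label{cover}
V_{\bar x}(3)-V_{\bar x}(-2)-\int_J|V'_{\bar x}|\,dt\le\sum_I\Delta(\bar x,I).
\end{equation}

Suppose that $\dim_\cH S<\sigma'<\sigma_P$ with $\sigma'>0$, and let $\epsilon>0$. By compactness and Vitali's lemma, there are finitely many disjoint balls $B_i=B_{r_i}(z_i)$ with $z_i\in S$, $r_i<1/10$, $\sum r_i^{\sigma'}<\epsilon$ and $S\subset\bigcup3B_i$.

Fix $\bar x\in X$. For each $i$ take $k$ with $l_k\le r_i<l_{k-1}$, and select the intervals $I$ of generation $k$ for which $\{\bar x\}\times I$ meets $3B_i$. Their number is bounded, and it is zero unless $|\bar x-\bar z_i|<3r_i$. By \eqref{Delta}, each of them satisfies
\[
\Delta(\bar x,I)\lesssim r_i\avg{|\nabla v|}_{5B_i}\lesssim r_i^{1-d}\int_{B_i}\cM(\mathbf 1_U|\nabla v|)\,dy.
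\]
Keep the maximal selected intervals. The uncovered part $Y'$ of $Y$ is compact, and $\{\bar x\}\times Y'$ does not meet $S$. So $\nabla v$ is bounded near this set. Cover $Y'$ by intervals of a late generation $k$. Their contribution to \eqref{cover} is $O(2^kl_k)$, which tends to zero as $k\to\infty$.

We pass to this limit in \eqref{cover} and integrate with respect to $\mu$. By \eqref{half}, H\"older's inequality and the maximal theorem,
\begin{align*}
1&\lesssim\sum_if(r_i)r_i^{1-d}\int_{B_i}\cM(\mathbf 1_U|\nabla v|)\,dy\\
&\lesssim\|\nabla v\|_{L^P(U)}\Big(\sum_ir_i^d\big(f(r_i)r_i^{1-d}\big)^{P'}\Big)^{1/P'}
\lesssim\|\nabla v\|_{L^P(U)}\,\epsilon^{1/P'}.
\end{align*}
This is impossible for small $\epsilon$, and \eqref{claim} follows.
\end{proof}

\section{Irregularity of minimizers: thin tubes}\label{S5}

In this section $m:=d-1-p>0$ and $\vartheta:=m/(p+\alpha)$, so that $s=1+\vartheta q$. Except in Section~\ref{unb} we assume $q>p+\alpha$, so that $s>d-p$.

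\subsection{Trees}
Let $\frC=\frC^n_{t,\beta}$, with one of the following choices.
\begin{itemize}
\item[(III)] $n=d$. We take $(t,\beta)=(s,2+\vartheta(q+3))$ if $s\le d$, and $(t,\beta)=(d,0)$ if $s>d$. The node $z_Q$ of $Q\in\cQ_k$ is the centre of $Q$.
\item[(IV)] $n=d-1$ and $(t,\beta)=(d-p,1-p)$. The node $z_Q$ of $Q\in\cQ_k$ is the point at height $l_k$ above the centre of $Q$.
\end{itemize}
Let $\Gamma_k$ be the union of the segments which join the node of a cube in $\cQ_k$ to the nodes of its children. To $\Gamma_0$ we add a horizontal half-line starting at the node of the unit cube $Q_0$. For small $\epsilon>0$ define $\rho_k$ by
\[
2^{nk}l_k\rho_k^m=\epsilon^m(k+1)^{-2}.
\]
Then $\rho_k^m\approx\epsilon^ml_k^{t-1}(k+1)^{\beta-2}$. Hence $\rho_{k+1}\approx\rho_k\lesssim\epsilon l_k$, uniformly in $\epsilon$. Put
\[
W=\bigcup_k\{\dist(\cdot,\Gamma_k)<\rho_k\},\qquad w_\Gamma=\sup_k\chi\big(\dist(\cdot,\Gamma_k)/\rho_k\big).
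\]
Then $w_\Gamma=1$ on $W$, and on each fixed ball $B$,
\begin{equation}\label{small}
\|w_\Gamma\|^p_{W^{1,p}(B)}\lesssim\sum_k2^{nk}l_k\rho_k^{d-1-p}\lesssim\epsilon^m.
\end{equation}
Fix $c\in(0,\frac12]$ with $c\rho_{k+1}\le\rho_k/2$ for all $k$. For $Q\in\cQ_k$ put $B_Q=B_{c\rho_k}(z_Q)$.

\begin{lemma}\label{tree}
Let $G\supset W$ and $\cE(v)<\infty$. Then $v^\Gamma(x)=\lim_k\avg v_{B_{Q_k(x)}}$ exists for $\mu$-a.e.\ $x$, and
\[
\int|v^\Gamma-\avg v_{B_{Q_0}}|\,d\mu\le C_\epsilon\,\cE(v)^{1/q}.
\]
\end{lemma}

\begin{proof}
The $\rho_k/2$-neighbourhoods of the segments in $\Gamma_k$ have bounded overlap. Their union $T_k$ has volume at most $C2^{nk}l_k\rho_k^{d-1}$, and its distance from $\R^d\setminus G$ is at least $\rho_k/2$. By \eqref{chain} and H\"older's inequality,
\[
\int|\avg v_{B_{Q_{k+1}(x)}}-\avg v_{B_{Q_k(x)}}|\,d\mu\lesssim2^{-nk}\rho_k^{1-d}\int_{T_k}|\nabla v|\,dy\lesssim(R_k\,\cE(v))^{1/q},
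\]
where
\[
R_k=\frac{l_k^q}{2^{nk}l_k\rho_k^{d-1+\alpha}}=\frac{(k+1)^2l_k^q}{\epsilon^m\rho_k^{p+\alpha}}
\le C_\epsilon(k+1)^2\big(l_k^{s-t}(k+1)^{2-\beta}\big)^{1/\vartheta}.
\]
If $t<s$, then $R_k$ decays geometrically. If $t=s$, then $R_k\le C_\epsilon(k+1)^{-q-1}$. In both cases $\sum R_k^{1/q}<\infty$.
\end{proof}

\subsection{Discontinuities}
In case (III) fix $\delta\in(0,1)$ and let $U=(-\delta,1+\delta)^d$. For small $\epsilon$ the triple $(w_\Gamma,W,U)$ is a block, and $w_\Gamma$ vanishes outside its slab.

\begin{proposition}\label{PIII}
For every sequence adapted to this block,
\[
\mu(\frC\setminus\Disc(v_j))\le C\|v_j\|_{W^{1,p}(U)}+o(1)\qquad(j\to\infty),
\]
where $C$ does not depend on $\epsilon$.
\end{proposition}

\begin{proof}
Because of the half-line, $B_{Q_0}$ is compactly contained in an unbounded component of $W$. By \eqref{term} and Lemma~\ref{tree}, $v_j^\Gamma\to1$ in $L^1(\mu)$. On the other hand, for $v\in W^{1,p}(U)$,
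\[
\int|\avg v_{Q_{k+1}(x)}-\avg v_{Q_k(x)}|\,d\mu\lesssim2^{-dk}l_k^{1-d}\sum_{Q\in\cQ_k}\int_Q|\nabla v|\,dy
\lesssim(2^{-dk}l_k^{p-d})^{1/p}\|\nabla v\|_{L^p(U)}.
\]
This is summable because $t>d-p$. So $v^*(x)=\lim_k\avg v_{Q_k(x)}$ exists $\mu$-a.e., and $\int|v^*|\,d\mu\le C\|v\|_{W^{1,p}(U)}$. Outside $\Disc(v_j)$ we have $v_j^\Gamma=v_j^*$, and therefore $1\le|1-v_j^\Gamma|+|v_j^*|$. Integrating this inequality proves the claim.
\end{proof}

\subsection{Non-Lebesgue points}
In case (IV) put $K=\frC\times\{0\}$, $h=h_{d-p,1-p}$ and $U=(-4,5)^d$. Fix $\epsilon$ so small that $\rho_k\le l_{k+1}/4$ for all $k$. Then $w_\Gamma$ vanishes in the lower half-space. A tilde denotes reflection in $\{x_d=0\}$.

Let $\Psi\colon\R\to[0,1]$ be smooth and $1$-periodic, equal to $0$ near $0$ and to $1$ near $\frac12$. Put $\psi(r)=\Psi(\log\log\log\frac1r)$ for $r<e^{-e}$, and $\psi(r)=0$ otherwise. Let $\phi=\psi(\dist(\cdot,K))$. By \eqref{cantor}, summing over dyadic $r<1$,
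\[
\int|\nabla\phi|^p\,dx\lesssim\sum_r\frac{r^d}{h(r)}\big(rL(r)\log L(r)\big)^{-p}=\sum_r\frac1{L(r)\log^pL(r)}<\infty.
\]
Approximation by $\psi(\max\{\dist(\cdot,K),r_0\})$ shows that $\phi\in W^{1,p}(\R^d)$.

On $D_Q:=B_{l_k/2}(z_Q)$, $Q\in\cQ_k$, we have $\dist(\cdot,K)\approx l_k$. Hence for $i=0,1$ there is an infinite set $N_i\subset\mathbb N$ such that $\phi=i$ on $D_Q$ and on $\widetilde D_Q$ whenever $Q\in\cQ_k$, $k\in N_i$. Put
\[
G_i=W\cup\bigcup_{k\in N_i}\bigcup_{Q\in\cQ_k}D_Q,\qquad G=G_1\cup\widetilde G_0,\qquad
w=\max\big\{w_\Gamma,\min\{\phi,1-\widetilde w_\Gamma\}\big\}.
\]
Then $w=1$ on $G_1$ and $w=0$ on $\widetilde G_0$, and $(w,G,U)$ is a block.

\begin{proposition}\label{PIV}
If $(v_j)$ is adapted to this block and $j$ is large, then $\NL(v_j)$ contains a compact set $\Sigma\subset K$ with $\cH^h(\Sigma)>0$.
\end{proposition}

\begin{proof}
Let $v=v_j$ and $k\in N_1$. By Poincar\'e's inequality,
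\[
|\avg v_{\frac12D_Q}-\avg v_{B_Q}|\lesssim\rho_k^{-d}l_k\int_{\frac12D_Q}|\nabla v|\,dy\qquad(Q\in\cQ_k).
\]
These balls have bounded overlap, and their distance from $\R^d\setminus G$ is at least $l_k/4$. Hence
\[
\int|\avg v_{\frac12D_{Q_k(x)}}-\avg v_{B_{Q_k(x)}}|\,d\mu\lesssim(l_k/\rho_k)^d\big(2^{-nk}l_k^{q-d-\alpha}\cE(v)\big)^{1/q}.
\]
Here $l_k/\rho_k$ grows like a power of $k$, and $2^{-nk}l_k^{q-d-\alpha}\lesssim l_k^{q-p-\alpha}$. So the right-hand side is summable in $k$. Thus for $\mu$-a.e.\ $x$, the means of $v$ over $\frac12D_{Q_k(x)}$ tend to $v^\Gamma(x)$ along $N_1$. In the same way, the means over the reflected balls tend to $(\widetilde v)^\Gamma(x)$ along $N_0$.

By \eqref{term} and Lemma~\ref{tree}, $v_j^\Gamma\to1$ and $(\widetilde v_j)^\Gamma\to0$ in $L^1(\mu)$. For large $j$ the two limits therefore differ on a set of positive measure. The balls have radius $l_k/4$ and lie in $B_{Cl_k}((x,0))$. So $(x,0)$ is not a Lebesgue point when the limits differ.
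\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
We use block (I), block (II) if $p<d$, and blocks (III) and (IV) if $p<d-1$. Translate and dilate them so that their cubes are compactly contained in $\Omega$ and their slabs are disjoint. We put block (III) lowest. Taking $\delta$ small, we arrange that the image of its unit cube misses less than $\varepsilon/2$ of the volume of $\Omega$.

Let $w_0$ be the function of block (III) with parameter $\epsilon$, and let $w_0=0$ if this block is absent. Let $w_i$, $i\ge1$, be the functions of the other blocks, which do not depend on this $\epsilon$. Put $w=w_0+\epsilon\sum_{i\ge1}w_i$, and let $G$ be the union of the open sets of the blocks. Then $w$ is bounded, smooth near $\partial\Omega$, and locally constant on $G$.

Apply Lemma~\ref{frame} and let $\eta\to\infty$ along a sequence. Then $v_\eta$ is adapted to block (III). After subtracting a constant and dividing by $\epsilon$, it is adapted to each of the other blocks. By \eqref{small}, $\|v_\eta\|_{W^{1,p}(\Omega)}\to0$ as $\epsilon\to0$, uniformly in $\eta$.

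Choose first $\epsilon$ small and then $\eta$ large. Lemma~\ref{gaps} and Propositions~\ref{PII}, \ref{PI} and~\ref{PIV} give (b), the failure of higher integrability, and $\dim_\cH\Sing(u_\eta)\ge\sigma$. If $p<d-1$, Proposition~\ref{PIII} shows that $\Disc(u_\eta)$ carries the Cantor measure of block (III), up to an arbitrarily small error. So its dimension is at least $\min\{d,s\}$. For $s>d$ that measure is normalized Lebesgue measure, and we get $|\Omega\setminus\Disc(u_\eta)|<\varepsilon$. If $p\ge d-1$, then $s<\sigma$. The upper bounds for the dimensions come from Theorem~\ref{T2}. \qed

\subsection{Unbounded minimizers}\label{unb}
We prove the second half of Theorem~\ref{T3}. Disjoint thin cylinders are also used to build unbounded solutions of linear equations in \cite{AAKT}.

Since \eqref{B} fails, $m>0$ and there is $\beta$ with $(d-1+\alpha)/q<\beta<m/p$. Fix a dense sequence in $(-1,1)^{d-1}$. Inductively, let $z_j$ be its first point outside $\bigcup_{i<j}\overline B_{2\rho_i}(z_i)$. Choose $\rho_j<1$ so small that the balls $\overline B_{2\rho_j}(z_j)$ are disjoint, lie in $(-1,1)^{d-1}$, and satisfy $\sum\rho_j^{m-\beta p}<\epsilon$. Their union $Z$ is dense, and $|Z|\lesssim\epsilon$. Every point of $(-1,1)^{d-1}\setminus Z$ is an accumulation point of $(z_j)$. Put
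\[
w(x)=\sum_j\rho_j^{-\beta}\chi(|\bar x-z_j|/\rho_j),\qquad G=\bigcup_jB_{\rho_j}(z_j)\times\R.
\]
Then $\|w\|^p_{W^{1,p}(\Omega)}\lesssim\epsilon$. Let $u=v_1$ be given by Lemma~\ref{frame}. On the $j$-th cylinder we have $u=\rho_j^{-\beta}$ for $|x_d|>1$. By \eqref{chain} and H\"older's inequality, for $|t|<1$,
\[
\avg u_{B_{\rho_j/2}((z_j,t))}\ge\rho_j^{-\beta}-C\rho_j^{-(d-1+\alpha)/q}\cE(u)^{1/q}\to\infty\qquad(j\to\infty).
\]
So $u$ is unbounded near every $x\in\Omega$ with $\bar x\notin Z$. \qed

\section{Regularity of minimizers}\label{S6}

Let $a\in\mathcal A^\alpha$ and let $u$ be a local minimizer. If $p<d-1$, put $m=d-1-p$. If $p\ge d-1$, let $m\in(0,1)$ be any number with $mq\le p(d-1+\alpha)$. Define
\[
p_*=\frac{p(d-1)}m>p,\qquad\vartheta=\frac m{d-1+\alpha-m}.
\]
For $p<d-1$ this agrees with the notation of Section~\ref{S5}. In all cases $W^{1,p}$ embeds into $L^{p_*}$ on spheres, and
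\[
\eqref{B}\iff q-p\alpha/m\le p_*\iff\vartheta(q-p)\le p.
\]

\subsection{A supremum estimate}
We run De Giorgi's iteration on well-chosen spheres, an idea of Bella and Sch\"affner \cite{BS} that is also used in \cite{HS}. The additional ingredient is \eqref{key}: on such a sphere, the weight is small wherever the solution is large.

\begin{proposition}\label{sup}
Let $B_r\Subset\Omega$, $k\in\R$, $M>0$, $N\ge1$ and $v=(u-k)_+$. Assume that \eqref{B} holds or that $v\le NM$ in $B_r$. There is $\epsilon=\epsilon(d,p,q,\alpha,m,N)>0$ such that
\begin{equation}\label{hyp}
\int_{B_r}\big(|\nabla v|^p+r^{-p}v^p\big)\,dx\le\epsilon M^pr^{d-p}\big(1+H(Mr^{-\gamma})^{q-p}\big)^{-\vartheta}
\end{equation}
implies $u\le k+M$ in $B_{r/2}$.
\end{proposition}

\begin{proof}
By \eqref{scal} we may take $k=0$ and $r=M=1$, with $B_1$ centred at the origin. Replacing $H$ by $1+H$, we may assume that $H\ge1$ and that the integral in \eqref{hyp} is at most $\epsilon H^{-\vartheta}$. Put
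\begin{gather*}
r_j=\tfrac12+2^{-j-1},\qquad\delta_j=r_j-r_{j+1}=2^{-j-2},\\
v_j=(u-1+2^{-j})_+,\qquad E_j=\int_{B_{r_j}}(v_j^p+|\nabla v_j|^p)\,dx.
\end{gather*}
Note that $v_j>\delta_j$ on $\{v_{j+1}>0\}$. Fix $j$ and write $\delta=\delta_j$ and $X=E_j/\delta$. Assume for now that
\begin{equation}\label{ind}
X\le c_1\delta^{p+m},
\end{equation}
where $c_1$ is a small constant.

\emph{Good spheres.} Let $e(\tau)=\int_{\partial B_\tau}(v_j^p+|\nabla v_j|^p)$ for $r_{j+1}<\tau<r_j$, and let $e=0$ elsewhere. By the weak type inequality, the middle third of $(r_{j+1},r_j)$ contains a set $T$ with $|T|\ge\delta/6$ on which $e\le\cM e\lesssim X$. By Sobolev's inequality on spheres, $\|v_j\|^p_{L^{p_*}(\partial B_\tau)}\lesssim e(\tau)$ for a.e.\ $\tau\in(r_{j+1},r_j)$. Let $\tau\in T$, $x\in\partial B_\tau$ and $t\le\delta/3$. H\"older's inequality on each sphere gives
\[
\avg{v_j^p}_{B_t(x)}\lesssim t^{-d}\,t^{d-1-m}\int_{\tau-t}^{\tau+t}e\lesssim t^{-m}X.
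\]

\emph{The weight on good spheres.} Suppose also that $a(x)>0$ and $v_{j+1}(x)>0$. Put $\rho=(2^{-\bar\alpha}a(x)/H)^{1/\alpha}$ and $t=\min\{\rho,\delta/3\}$. By \eqref{H}, $\sup a\le3^{\bar\alpha}\inf a$ on $B_t(x)$. So Lemma~\ref{Lie}(i) yields $v_j(x)^p\lesssim t^{-m}X$. As $v_j(x)>\delta$, assumption \eqref{ind} excludes $t=\delta/3$. Thus $t=\rho$, and
\begin{equation}\label{key}
a\lesssim H\,X^{\alpha/m}v_j^{-p\alpha/m}\qquad\text{on }\partial B_\tau\cap\{v_{j+1}>0\},\quad\tau\in T.
\end{equation}
On this set $v_j^p\le\delta^{-C}v_j^{p_*}$ and $v_j^{q-p\alpha/m}\lesssim\delta^{-C}v_j^{p_*}$. The second bound uses $v_j>\delta$ if \eqref{B} holds, and $v_j\le N$ otherwise. Therefore, for a.e.\ $\tau\in T$,
\[
\int_{\partial B_\tau}(v_{j+1}^p+av_{j+1}^q)\lesssim\delta^{-C}\big(X^{\frac{d-1}m}+HX^{\frac{d-1+\alpha}m}\big).
\]

\emph{Iteration.} Let $\zeta(x)=|T\cap(|x|,\infty)|/|T|$. Then $\zeta=1$ on $B_{r_{j+1}}$ and $|\nabla\zeta(x)|\le6\delta^{-1}\mathbf 1_T(|x|)$ a.e. By \eqref{cacc} and Poincar\'e's inequality for $\zeta^qv_{j+1}$,
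\[
E_{j+1}\le C^{j+1}E_j\big(E_j^\theta+HE_j^{1/\vartheta}\big),\qquad\theta:=\frac{d-1-m}m\in(0,1/\vartheta).
\]
Put $Y_j=H^\vartheta E_j\ge E_j$. If $Y_j\le c_1\delta_j^{p+m+1}$, then \eqref{ind} holds, and we obtain $Y_{j+1}\le C_1^{j+1}Y_j^{1+\theta}$. Let $D=\max\{C_1^{1/\theta},2^{p+m+1}\}$. For small $\epsilon$, induction gives $Y_j\le\epsilon D^{-j}$ for all $j$. Hence $u\le1$ in $B_{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Assume \eqref{B}, fix $B_r\Subset\Omega$ and take $M=1$. Then \eqref{hyp} holds for large $k$, both for $u$ and for $-u$. So $u$ is bounded in $B_{r/2}$. The counterexample was given in Section~\ref{unb}.
\end{proof}

\subsection{A regularity criterion}

\begin{lemma}\label{decay}
For every $\gamma'\in(0,1)$ there are $\theta\in(0,1)$ and $\epsilon_1>0$ with the following property. If $u$ is a local minimizer in $B_1$ with $\osc_{B_1}u\le1$, and $H\le\epsilon_1$, then $\osc_{B_\theta}u\le\theta^{\gamma'}$.
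\end{lemma}

\begin{proof}
Take $\Lambda_0$ from Lemma~\ref{Lie}(ii), and choose $\theta\le1/8$ with $(8\Lambda_0+2)\theta\le\theta^{\gamma'}$. Suppose that the claim fails for minimizers $0\le u_j\le1$ with weights $a_j$ and constants $H_j\to0$. We pass to subsequences without further notice.

Let $\lambda_j=(1+a_j(0))^{-1}\to\lambda$. By \eqref{H}, $b_j:=\lambda_ja_j\to1-\lambda$ uniformly. Put $\mathsf A_j(x,\xi)=(\lambda_j|\xi|^{p-2}+b_j|\xi|^{q-2})\xi$. Let $P=p$ if $\lambda=1$, and $P=q$ otherwise. By \eqref{cacc}, $\lambda_j|\nabla u_j|^p+b_j|\nabla u_j|^q$ is bounded in $L^1_\loc$. Hence $u_j\to z$ weakly in $W^{1,P}_\loc$ and strongly in $L^q_\loc$, and $\mathsf A_j(\cdot,\nabla u_j)\rightharpoonup F$ in $L^{q'}_\loc$, where $\operatorname{div}F=0$. If $\lambda=1$, then $b_j|\nabla u_j|^{q-1}\to0$ in $L^{q'}_\loc$. So $F\in L^{P'}_\loc$ in both cases.

For $\zeta\in C_0^\infty(B_1)$ we therefore have
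\[
\int\zeta\,\mathsf A_j(x,\nabla u_j)\cdot\nabla u_j=-\int u_j\,\mathsf A_j(x,\nabla u_j)\cdot\nabla\zeta\ \longrightarrow\ -\int zF\cdot\nabla\zeta=\int\zeta F\cdot\nabla z.
\]
We can thus pass to the limit in $\int\zeta(\mathsf A_j(x,\nabla u_j)-\mathsf A_j(x,\xi))\cdot(\nabla u_j-\xi)\ge0$, for $\zeta\ge0$ and constant $\xi$. We get $(F-A_\lambda(\xi))\cdot(\nabla z-\xi)\ge0$ a.e.\ for all $\xi$, and Minty's argument gives $F=A_\lambda(\nabla z)$. By Lemma~\ref{Lie}(ii), $|z-z(0)|\le4\Lambda_0\theta$ in $B_{4\theta}$.

It follows that $(u_j-z(0)-4\Lambda_0\theta)_+\to0$ in $L^q(B_{4\theta})$. By \eqref{cacc}, multiplied by $\lambda_j$, the convergence holds in $W^{1,p}(B_{2\theta})$. Apply Proposition~\ref{sup} with $r=2\theta$, $M=\theta$ and $N=1/\theta$. For large $j$ it gives $u_j\le z(0)+(4\Lambda_0+1)\theta$ in $B_\theta$. The lower bound is symmetric. So $\osc_{B_\theta}u_j\le\theta^{\gamma'}$, a contradiction.
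\end{proof}

From now on $u$ is locally bounded. For a fixed point $x$ we write $B_r=B_r(x)$ and $\omega(r)=\osc_{B_r}u$.

\begin{proposition}\label{crit}
There is $c_0=c_0(d,p,q,\alpha,H)>0$ such that every $x\in\Sing(u)$ satisfies
\begin{equation}\label{low}
\omega(r)\ge c_0r^\gamma\qquad\text{for all }r<\dist(x,\partial\Omega).
\end{equation}
\end{proposition}

\begin{proof}
Choose $\gamma'\in(0,1)$ with $q<p+\min\{\alpha,1\}/(1-\gamma')$. Then $\gamma'>\gamma$. Take $\theta$ and $\epsilon_1$ from Lemma~\ref{decay}, and define $c_0$ by $H(2c_0)^{q-p}=\epsilon_1$.

Suppose that $\omega(r)<M:=c_0r^\gamma$ for some $r$, and let $y\in B_{r/2}$. For the radii $r_j=\theta^jr/2$ and the heights $M_j=\theta^{j\gamma'}M$, the constant \eqref{scal} is at most $\epsilon_1$. By induction, Lemma~\ref{decay} gives $\osc_{B_{r_j}(y)}u\le M_j$ for all $j$. So $u\in C^{0,\gamma'}$ near $x$, and Lemma~\ref{BCM} shows that $x\notin\Sing(u)$.
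\end{proof}

\subsection{Proof of Theorem~\ref{T2}(b) and (c)}
Here $0<\gamma<1$. Put
\[\beta=\vartheta(q-p)-p,\qquad s_\vartheta=d-p+\vartheta(q-p-\alpha).\]
Then $s_\vartheta=s$ for $p<d-1$. Apply Proposition~\ref{sup} to $\pm u$ at the level of their mean, and use Poincar\'e's inequality. We obtain the following statement. Suppose that $M\ge c_2r^\gamma$ and $\omega(r/2)>2M$, and that either \eqref{B} holds or $\omega(r)\le NM$. Then
\begin{equation}\label{en}
\int_{B_r}|\nabla u|^p\,dy\ge c\,M^{-\beta}r^{s_\vartheta},
\end{equation}
with $c>0$ independent of $M$ and $r$.

\emph{Part (c).} Let $x\in\Disc(u)$. For small $r$, estimate \eqref{en} applies with $M=\omega(0+)/4$ and $N=8$. By \eqref{dens}, $\cH^{s_\vartheta}(\Disc(u))=0$ if $0<s_\vartheta<d$. This settles the case $p<d-1$, $s<d$. It also settles $p=d-1$, where $s_\vartheta\to1$ as $m\to0$.

Let $s=d$. For a.e.\ $x$, the functions $(u(x+r\,\cdot)-u(x))/r$ converge in $W^{1,p}(B_1(0))$ as $r\to0$, see \cite[Section 6.1]{EG}. Fix such an $x$ and any $M>0$, and take $k=u(x)+M$. The left-hand side of \eqref{hyp} is then $o(r^d)$, while the right-hand side is at least $c(M)r^d$. So $u\le u(x)+2M$ near $x$. The same argument applies to $-u$, and hence $|\Disc(u)|=0$.

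Let $p>d-1$. As in \cite{Man}, the maximum principle and Morrey's inequality on the spheres $\partial B_\tau$, $r<\tau<2r$, give $\omega(r)^p\lesssim r^{p-d}\int_{B_{2r}}|\nabla u|^p$. This implies continuity for $p\ge d$. For $p<d$ we use \eqref{dens}.

\emph{Part (b).} Let $x\in\Sing(u)$. Suppose first that \eqref{B} holds. By \eqref{low} we may use \eqref{en} with $M=c_0r^\gamma/5$. This gives $\int_{B_r}|\nabla u|^p\ge cr^\sigma$ for all small $r$. By \eqref{dens}, $\cH^\sigma(\Sing(u))=0$.

Now suppose that \eqref{B} fails, so that $p<d-1$ and $\beta>0$. Fix $N\ge2$ with $N^\beta\ge2^s$, and put $r_j=2^{-j}r$. Since $\gamma<1$, \eqref{low} shows that there is a first $j\ge0$ with $\omega(r_{j+1})>\omega(r_j)/N$. Let $M=\omega(r_j)/(2N)$. Then $c_0r_j^\gamma/(2N)\le M\le N^{-j}\omega(r)$. Estimate \eqref{en} on $B_{r_j}$, with $2N$ in place of $N$, yields
\[
\int_{B_r}|\nabla u|^p\,dy\ge c\,N^{j\beta}2^{-js}\,\omega(r)^{-\beta}r^s\ge c\,\omega(r)^{-\beta}r^s.
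\]
If $s<d$, we conclude by \eqref{dens}. If $s=d$, this inequality shows that every $x\in\Sing(u)$ which is a Lebesgue point of $|\nabla u|^p$ lies in $\Disc(u)$. By part (c), $|\Sing(u)|=0$. \qed

\subsection{Proof of Theorem~\ref{T2}(a)}
Suppose that $x\in\Sing(u)$. By Lemma~\ref{Lie}(i), $a(x)=0$, so $a\le Hr^\alpha$ in $B_r$. We show that $\omega(r)=o(r^\gamma)$, which contradicts \eqref{low}. This is clear if $\gamma<0$.

Let $v=(u-k)_+$, $A=A(\cdot,\nabla u)$ and $\zeta\in C_0^\infty(\Omega)$ with $0\le\zeta\le1$. Testing with $\zeta\min\{v/t,1\}$, $t>0$, gives
\begin{equation}\label{flux}
\frac1t\int_{\{k<u<k+t\}}\zeta A\cdot\nabla u\,dy=-\int\min\{v/t,1\}\,A\cdot\nabla\zeta\,dy.
\end{equation}
Letting $t\to0$, we see that $\zeta\mapsto-\int_{\{u>k\}}A\cdot\nabla\zeta$ is a nonnegative Radon measure $\nu$. It vanishes in every ball on which $u\ge k$. Next let $\delta>0$ and test with $\zeta^q(\delta^{1-p}-(v+\delta)^{1-p})$. Young's inequality gives
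\begin{equation}\label{log}
\int\zeta^q|\nabla\log(v+\delta)|^p\lesssim\int\big(|\nabla\zeta|^p+a(v+\delta)^{q-p}|\nabla\zeta|^q\big)+\delta^{1-p}\int\zeta^q\,d\nu.
\end{equation}

\emph{The case $\gamma=0$.} Here $a\le Hr^{q-p}$ in $B_r$. Suppose that $\omega_0=\omega(0+)>0$. Let $r$ be small and $k=\inf_{B_r}u$. Replacing $u$ by $-u$ if necessary, we have $v\ge\omega_0/2$ on half of $B_{r/2}$. Let $\delta<\min\{1,\omega_0/8\}$. By \eqref{log} and Poincar\'e's inequality,
\[
|\{v<\delta\}\cap B_{r/2}|\lesssim r^d\log^{-p}(\omega_0/(4\delta)).
\]
By \eqref{cacc}, the function $z=(\delta-v)_+$ satisfies
\[
\int_{B_{r/4}}(|\nabla z|^p+r^{-p}z^p)\,dy\lesssim\delta^pr^{d-p}\log^{-p}(\omega_0/(4\delta)).
\]
Apply Proposition~\ref{sup} to $-u$, with $M=\delta/2$ and $N=2$. For some $\delta$ independent of $r$, it gives $v\ge\delta/2$ in $B_{r/8}$. Hence $\omega(r/8)\le\omega(r)-\delta/2$ for all small $r$, which is impossible.

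\emph{The case $\gamma>0$.} Condition \eqref{R} now means that $p>d$ and $\gamma\le\gamma_*:=\frac{p-d}{p-1}$. Fix $\zeta$ equal to $1$ near $x$, and use \eqref{flux} with $k=\inf_{B_r}u$ and $t=\omega(r)$. We get $\int_{B_r}|\nabla u|^p\lesssim\omega(r)$. Morrey's inequality then gives $\omega(r)\lesssim r^{\gamma_*}$, an estimate first obtained in \cite{HO}.

To improve it, take $k=u(x)$ and $\delta=\epsilon r^{\gamma_*}$ with $0<\epsilon<1$. Use \eqref{log} with a standard cut-off which equals $1$ on $B_{2r}\setminus B_{r/2}$ and is supported in $B_{4r}\setminus\{x\}$. On $B_{4r}$ we have $a(v+\delta)^{q-p}\lesssim r^{q-p}$, because $\gamma\le\gamma_*$. Therefore
\[
\int_{B_{2r}\setminus B_{r/2}}|\nabla\log(v+\delta)|^p\,dy\lesssim r^{d-p}\big(1+\epsilon^{1-p}\nu(B_{4r}\setminus\{x\})\big).
\]
Now $\nu(B_{4r}\setminus\{x\})\to0$ as $r\to0$. So for small $r$, Morrey's inequality bounds the oscillation of $\log(v+\delta)$ on $\partial B_r$ by a constant independent of $\epsilon$. By the minimum principle, $v$ vanishes somewhere on $\partial B_r$. Thus $v\lesssim\epsilon r^{\gamma_*}$ on $\partial B_r$, and by the maximum principle also in $B_r$. The same holds for $-u$. Since $\epsilon$ is arbitrary, $\omega(r)=o(r^{\gamma_*})=o(r^\gamma)$. \qed

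\section{Comparison with the approach of \cite{BDS}}\label{S7}

The pairing of a competitor with an auxiliary function in Section~\ref{S4} is taken from \cite{BDS20,BDS}. There the singular set has the form $X\times\{0\}$ or $\{0\}\times Y$. In case (I) both factors are Cantor sets, and the dimension $\gamma$ of $Y$ matches the critical H\"older exponent in Proposition~\ref{crit}. The tubes of Section~\ref{S5} replace the cones of \cite{BDS}. For $p<d-1$ a tube of length $l$ and radius $\rho$ costs only $l\rho^{d-1-p}$ in $p$-energy. Lemma~\ref{tree} permits $\rho\approx l^{q/(p+\alpha)}$ up to logarithms, and the cost is then $l^s$.

For $p=d-1$ we have found the maximal dimension of $\Disc(u)$, which is $1$, but we do not decide whether its $\cH^1$-measure can be positive. We have not treated the variable exponent and borderline models of \cite{BDS}.

\end{document}
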